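\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ov}{\overline}
\numberwithin{equation}{section}
\begin{document}

\title{\bf The Exponent in Ingham's Zero Density Estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.} Let $N(\sigma,T)$ count the zeros
$\beta+i\gamma$ of $\zeta(s)$ with $\beta\geq\sigma$ and $0<\gamma\leq T$.
In 1940, A. E. Ingham showed that
$$
N(\sigma,T)\ll T^{\frac{3(1-\sigma)}{2-\sigma}}(\log T)^5.
$$
The exponent was lowered for $\sigma>\frac34$ by M. N. Huxley in 1972, and
for $\sigma>\frac7{10}$ by L. Guth and J. Maynard in 2024. For
$\frac12<\sigma\leq\frac7{10}$ it has remained the best known.

We lower it in all of the remaining range. For each fixed
$\frac12<\sigma\leq\frac34$, we prove
$$
N(\sigma,T)\ll T^{\frac{3(1-\sigma)}{2-\sigma}-10^{-5}(\sigma-\frac12)^3}.
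$$
}

\section{Introduction}

Let $N(\sigma,T)$ be the number of zeros $\beta+i\gamma$ of $\zeta(s)$,
counted with multiplicity, for which $\beta\geq\sigma$ and
$0<\gamma\leq T$. In 1940, A. E. Ingham [11] proved
\begin{equation}\label{ingham}
N(\sigma,T)\ll T^{\frac{3(1-\sigma)}{2-\sigma}}(\log T)^5 .
\end{equation}

In 1946, A. Selberg [23] obtained the bound
$T^{1-\frac14(\sigma-\frac12)}\log T$, and in 1983 M. Jutila [13] replaced
$\frac14$ by any constant less than $1$. These bounds are stronger than
\eqref{ingham} only when $\sigma$ tends to $\frac12$ with $T$.

In 1972, M. N. Huxley [10] obtained the exponent
$\frac{3(1-\sigma)}{3\sigma-1}$, which is smaller than Ingham's for
$\sigma>\frac34$. In 2024, L. Guth and J. Maynard [8] proved
\begin{equation}\label{gm}
N(\sigma,T)\ll T^{\frac{15(1-\sigma)}{3+5\sigma}+\e},
\end{equation}
which improves \eqref{ingham} for $\sigma>\frac7{10}$. As far as we know,
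no smaller exponent than Ingham's has been published for any
$\frac12<\sigma\leq\frac7{10}$.

The critical case in \eqref{ingham} is a zeta sum of length
$N=T^{1/(4-2\sigma)}$. For $\frac12<\sigma\leq\frac34$, this length lies
between $T^{1/3}$ and $T^{2/5}$. The mean value theorem gives
\begin{equation}\label{trivial}
\int_T^{2T}\Bigl|\sum_n w\Bigl(\frac nN\Bigr)n^{it}\Bigr|^6dt\ll N^{6+\e}
\end{equation}
for a smooth weight $w$, and any power saving here lowers Ingham's exponent.

The twelfth moment estimate of D. R. Heath-Brown [9], proved in 1978, gives
such a saving for $N>T^{5/12+\e}$. In 2026, A. de Faveri and M. Pandey [3]
improved the sixth moment of $\zeta(\frac12+it)$, which extends the range to
$N>T^{37/90+\e}$. Both lengths exceed $T^{2/5}$.

The related additive problem is to average $\sum_{n\leq X}d_3(n)d_3(n+h)$
over $h\leq H$. In 2012, S. Baier, T. D. Browning, G. Marasingha and L. Zhao
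[1] saved a power for $H\geq X^{1/6+\e}$. In 2025, R. Pal and S. Pal [20]
reached the same range for cusp forms on ${\rm GL}(3)$. K. Matom\"aki,
M. Radziwi\l\l\ and T. Tao [18] treated much shorter averages, but without a
power saving.

We save a power in \eqref{trivial} for
$T^{1/3+\e}\leq N\leq T^{2/3}$ and deduce the following result.

\medskip
{\bf Theorem}. For each fixed $\sigma$ with $\frac12<\sigma\leq\frac34$,
\begin{equation}\label{main}
N(\sigma,T)\ll_\sigma
T^{\frac{3(1-\sigma)}{2-\sigma}-10^{-5}(\sigma-\frac12)^3}.
\end{equation}

The main tool is a large sieve inequality for Kloosterman sums, given in
Section 4. It rests on the estimate for a complete sum in Section 3. In
Section 5 we apply it to \eqref{trivial}, and in Section 6 we count the
zeros.

We write $e(x)=e^{2\pi ix}$, and $n\sim N$ means $N<n\leq2N$. The letters
$p$ and $\ell$ denote primes. A bar over a residue denotes its inverse, and
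$S(m,n;c)$ is the Kloosterman sum. The small positive constant $\e$ may
change from line to line, except in Section 6. For a matrix $Q$, $\|Q\|_n$
is the $\ell^n$ norm of its singular values, and ``norm'' alone means the
operator norm.

\section{Some lemmas}

{\bf Lemma 1}. For any complex numbers $a_n$,
$$
\int_0^T\Bigl|\sum_{n\leq N}a_nn^{-it}\Bigr|^2dt\ll(T+N)\sum_{n\leq N}|a_n|^2 .
$$

See Theorem 9.1 of [12].

\medskip
{\bf Lemma 2}. For $T\geq2$,
$$
\int_0^T|\zeta(\tfrac12+it)|^4dt\ll T(\log T)^4 .
$$

See Section 7.6 of [25].

\medskip
{\bf Lemma 3} (Young). For any complex numbers $a_{d,d'}$,
$$
\sum_{q\leq Q}\ \sum_{\substack{\chi\bmod q\\ \chi\ {\rm primitive}}}
\Bigl|\sum_{\substack{d,d'\leq U\\(d,d')=1}}a_{d,d'}\chi(d)\ov\chi(d')\Bigr|^2
\ll(Q^2+U^2)^{1+\e}\sum_{d,d'}|a_{d,d'}|^2 .
$$

This is Corollary 1.4 of [26].

\medskip
{\bf Lemma 4}. Let $n$ be even, and let $T_1,\dots,T_k$ be Hermitian
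$r\times r$ matrices of norm at most $1$. Then
$$
\Bigl\|\sum_iT_i\Bigr\|_n\ll_n
\Bigl(\sum_{i_1,\dots,i_n\ {\rm distinct}}
|\Tr(T_{i_1}\cdots T_{i_n})|\Bigr)^{1/n}+k^{1/2}r^{1/n}.
$$

Proof. The argument is that of G. Pisier [21]. Put $x=\|\sum T_i\|_n$ and
$y=k^{1/2}r^{1/n}$. For a partition $\pi$ of $\{1,\dots,n\}$, let $\Phi(\pi)$
be the sum of $\Tr(T_{i_1}\cdots T_{i_n})$ over the tuples which are constant
on each block. The partition into singletons gives $x^n$.

Suppose that $\pi$ has $s<n$ singletons. Then it has at most $(n-s)/2$ other
blocks. Fix the indices on these blocks, sum over the singletons, and use
H\"older's inequality for traces. This gives $|\Phi(\pi)|\leq x^sy^{n-s}$.

By M\"obius inversion on partitions, the sum of the traces over distinct
indices is therefore $x^n+O_n(\sum_{s<n}x^sy^{n-s})$. Either $x\ll_ny$, or
this is at least $x^n/2$. The lemma follows.

\medskip
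Now fix a smooth real function $w$ supported in $[\frac12,2]$. Let $N$ be
large, put $X=N^3$ and $W({\bf x})=w(x_1)w(x_2)w(x_3)$, and define
$$
G(\alpha)=\sum_{{\bf n}\in\mathbb Z^3}W\Bigl(\frac{\bf n}N\Bigr)
e(\alpha n_1n_2n_3).
$$

{\bf Lemma 5}. If $(b,d)=1$, $d\leq X$ and $|\alpha-b/d|\leq d^{-2}$, then
$$
G(\alpha)\ll X^\e\Bigl(\frac Xd+N^2+d\Bigr).
$$

Proof. Summing over $n_3$, we get
$$
G(\alpha)\ll X^\e\sum_{n\leq4N^2}\min(N,\|\alpha n\|^{-1}),
$$
where $\|x\|$ is the distance from $x$ to $\mathbb Z$. Each block of $d$
consecutive values of $n$ contributes $O(N+d\log2d)$ to the last sum.

\medskip
The next lemma is a form of the Voronoi formula for $d_3(n)$.

\medskip
{\bf Lemma 6}. Let $(a,c)=1$, let $\beta$ be real, and put
$Y=c(1+X|\beta|)$. Suppose that $Y\leq X$ and $Y^3X^{\e-1}\leq M\leq X^3$.
Then
\begin{equation}\label{vor}
G\Bigl(\frac ac+\beta\Bigr)=\sum_{f|c}G_f(a,c,\beta)
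+O\Bigl(\frac{X^{1+\e}}Y\Bigr),
\end{equation}
where
$$
G_f(a,c,\beta)=\frac{Xf}{c^2}\sum_{0<|m|\leq M/f^2}
A_f(m;c,\beta)\,S\Bigl(\ov a,m;\frac cf\Bigr).
$$
The coefficients $A_f(m;y,\beta)$ are defined for all real $y>0$, do not
depend on $a$, and satisfy
\begin{equation}\label{coef}
A_f(m;y,\beta)\ll X^\e(1+X|\beta|)^{-3/2},\qquad
y\frac{\partial}{\partial y}A_f(m;y,\beta)\ll X^\e .
\end{equation}
Moreover,
\begin{equation}\label{onemod}
\sum_{\substack{a\bmod c\\(a,c)=1}}|G_f(a,c,\beta)|^2
\ll\frac{X^{2+\e}M}{Y^3}\Bigl(\frac cf+\frac M{f^2}\Bigr).
\end{equation}

Proof. By Poisson summation,
$$
G\Bigl(\frac ac+\beta\Bigr)=\frac X{c^3}\sum_{{\bf m}\in\mathbb Z^3}
C({\bf m})\,\widehat W_\beta\Bigl(\frac{N{\bf m}}c\Bigr),
$$
where
\begin{align*}
C({\bf m})&=\sum_{{\bf n}\bmod c}
e\Bigl(\frac{an_1n_2n_3+{\bf m}\cdot{\bf n}}c\Bigr),\\
\widehat W_\beta(\xi)&=\int W({\bf x})
e(\beta Xx_1x_2x_3-\xi\cdot{\bf x})\,d{\bf x}.
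\end{align*}

We treat the terms with $m_1m_2m_3=0$ by inclusion and exclusion. Imposing
$m_i=0$ amounts to replacing the sum over $n_i$ by an integral, and
$e(an_1n_2n_3/c)$ by its mean over $n_i$ modulo $c$. The mean over $n_3$ is
the indicator of $c|n_1n_2$. The mean over $n_2,n_3$ is $(n_1,c)/c$, and the
mean over all three variables is $O(c^{\e-1})$. In each case the integral
over $n_3$ is $O(N(1+X|\beta|)^{-1})$. Hence these terms contribute
$O(X^{1+\e}/Y)$.

For the other terms, sum over $n_3$ in $C({\bf m})$ and sort $n_1$ according
to $d=(n_1,c)$. This gives
$$
C({\bf m})=c\sum_{d|(c,m_2,m_3)}d\,
S\Bigl(m_1,-\ov a\,\frac{m_2m_3}{d^2};\frac cd\Bigr).
$$
The Selberg--Kuznetsov identity [17] states that
$$
S(u,v;q)=\sum_{g|(u,v,q)}g\,S(1,uv/g^2;q/g).
$$
Therefore
$$
C({\bf m})=c\sum_{f|c}f\,b({\bf m},f)\,
S\Bigl(\ov a,-\frac{m_1m_2m_3}{f^2};\frac cf\Bigr),
$$
where $b({\bf m},f)$ counts the factorizations $f=dg$ with $d|(m_2,m_3)$ and
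$g|(m_1,m_2m_3/d^2)$. It vanishes unless $f^2|m_1m_2m_3$. We define
$$
A_f(m;y,\beta)=\sum_{m_1m_2m_3=-mf^2}b({\bf m},f)\,
\widehat W_\beta\Bigl(\frac{N{\bf m}}y\Bigr).
$$
By repeated partial integration, the terms with some $|m_i|>X^{\e/3}Y/N$ are
negligible. This proves \eqref{vor}.

The Hessian determinant of $x_1x_2x_3$ is $2x_1x_2x_3$, which does not vanish
on the support of $W$. So
$\widehat W_\beta(\xi)\ll(1+X|\beta|)^{-3/2}$ uniformly in $\xi$; see
Theorem 1 in Chapter VIII of [24]. By partial integration,
$\xi\cdot\nabla\widehat W_\beta(\xi)$ is an integral of the same kind, with
$W$ replaced by
$$
-3W-{\bf x}\cdot\nabla W-6\pi i\beta Xx_1x_2x_3W.
$$
It is therefore $O(1)$, and \eqref{coef} follows.

Finally put $q=c/f$. Each class modulo $q$ contains $f$ classes modulo $c$,
and orthogonality gives
\begin{align*}
\sum_{u\bmod q}\Bigl|\sum_mA_f\,S(u,m;q)\Bigr|^2
&\leq q\sum_{x\bmod q}\Bigl|\sum_mA_f\,e\Bigl(\frac{mx}q\Bigr)\Bigr|^2\\
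&\ll q\Bigl(q+\frac M{f^2}\Bigr)\sum_m|A_f|^2 .
\end{align*}
With \eqref{coef}, this yields \eqref{onemod}.

\section{An estimate for a complete sum}

In this section indices are read modulo $n$.

\medskip
{\bf Proposition 1}. Let $q$ be a prime and $n\geq2$. Let
$\omega_1,\dots,\omega_n\in\mathbb F_q$ be distinct, and let
$h_1,\dots,h_n\in\mathbb F_q^\times$. Then
\begin{equation}\label{complete}
\sum_{\substack{z_1,\dots,z_n\in\mathbb F_q\\ z_i\neq\omega_{i-1},\,\omega_i}}
\ \prod_{i=1}^nS\bigl(h_i,\ \ov{z_i-\omega_i}-\ov{z_{i+1}-\omega_i};\,q\bigr)
\ll_nq^n .
\end{equation}

Proof. We may assume that $q$ is odd.

\medskip
1. The passage to the projective line

\medskip
Let $g_i(t)$ be the unipotent transformation of $\mathbb P^1$ which fixes
$\omega_i$ and satisfies
$$
\frac1{g_i(t)z-\omega_i}=\frac1{z-\omega_i}-t .
$$
Define a matrix $E_i$, indexed by $\mathbb P^1(\mathbb F_q)$, by
$$
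E_i(z,z')=\frac1q\sum_{t\in\mathbb F_q:\ g_i(t)z=z'}S(h_i,t;q).
$$
Its row and column at $\omega_i$ vanish, since $\sum_tS(h_i,t;q)=0$. On the
other points it is a convolution in the coordinate $1/(z-\omega_i)$, with
eigenvalues $0$ and $e(h_i\ov x/q)$ for $x\neq0$. So its norm is $1$.

The left side of \eqref{complete} is $q^n$ times the trace of the product of
the $E_i$, after their rows and columns at $\infty$ are replaced by zero.
This replacement changes each $E_i$ by a matrix of rank and norm at most
$2$, so it changes the trace by $O(n)$. Thus it suffices to prove
\begin{equation}\label{onZ}
\sum_{({\bf z},{\bf t})\in Z(\mathbb F_q)}\ \prod_{i=1}^nS(h_i,t_i;q)\ll_nq^n,
\end{equation}
where
$$
Z=\{({\bf z},{\bf t})\in(\mathbb P^1)^n\times\mathbb A^n:\
z_{i+1}=g_i(t_i)z_i\ \text{for all }i\}.
$$

We use $l$-adic cohomology over $\ov{\mathbb F}_q$, with $l\neq q$. Let
$\mathcal K_i$ be the sheaf on $\mathbb A^1$ obtained as $R^1{\rm pr}_!$ of
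the Artin--Schreier sheaf of $h_ix+t/x$, where ${\rm pr}$ forgets
$x\in\mathbb G_m$. The other direct images vanish. So $\mathcal K_i$ has
trace function $-S(h_i,t;q)$, and it is mixed of weights at most $1$. It is
lisse on $\mathbb G_m$, has unipotent local monodromy at $0$, and is totally
wild at $\infty$; see Theorem 4.1.1 of [15]. Put
$\mathcal F=\bigotimes_it_i^*\mathcal K_i$ on $Z$.

Up to a shift, $H_c^*(Z,\mathcal F)$ is the cohomology of the exponential sum
on $Z\times\mathbb G_m^n$ with phase $\sum(h_ix_i+t_i/x_i)$. Divide $Z$ into
$2^n$ affine pieces according to which $z_i$ are infinite. Then the bounds of
N. M. Katz [16] show that the total dimension of this cohomology is $O_n(1)$.
By Deligne's theorem [4, 3.3.1], $H_c^k(Z,\mathcal F)$ has weights at most
$n+k$. By the trace formula, \eqref{onZ} will follow from
\begin{equation}\label{vanish}
H_c^k(Z,\mathcal F)=0\qquad(k>n).
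\end{equation}

\medskip
2. The cohomology without supports

\medskip
The projection $\pi:Z\to\mathbb A^n$ is proper. Its fibre over ${\bf t}$ is
the set of fixed points of $g_n(t_n)\cdots g_1(t_1)$. This set is finite
unless the product is the identity, and then it is $\mathbb P^1$.

Since $\omega_1\neq\omega_2$, the product $g_2(t_2)g_1(t_1)$ determines $t_1$
and $t_2$. So the identity occurs only on a closed set of dimension at most
$n-2$. Hence $R^2\pi_*\mathcal F$ is supported on this set, and
$R^b\pi_*\mathcal F=0$ for $b\neq0,2$.

By Artin's theorem, a constructible sheaf on an affine variety has no
cohomology above the dimension of its support. The Leray spectral sequence
now gives $H^k(Z,\mathcal F)=0$ for $k>n$.

\medskip
3. A reduction at the boundary

\medskip
Put $u_i=z_i-\omega_i$ and $v_i=z_{i+1}-\omega_i$. The equations of $Z$ are
\begin{equation}\label{eqs}
v_i-u_i=t_iu_iv_i\qquad(1\leq i\leq n).
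\end{equation}
Their multihomogeneous forms define a closed subscheme $\ov Z$ of
$(\mathbb P^1)^n\times(\mathbb P^1)^n$. Let $j:Z\to\ov Z$ be the open
inclusion. We claim that $Rj_*\mathcal F$ has zero stalk at every geometric
point $P$ of $\ov Z\setminus Z$. This will give
$H_c^k(Z,\mathcal F)=H^k(Z,\mathcal F)$, and hence \eqref{vanish}.

Let $I$ be the nonempty set of $i$ with $t_i(P)=\infty$. We work on the
strict henselization at $P$. Suppose that $i\notin I$. If $t_i(P)\neq0$, then
$t_i^*\mathcal K_i$ is constant there. If $t_i(P)=0$, then by unipotence
$t_i^*\mathcal K_i$ lies in the triangulated category generated by the
constant sheaf and the constant sheaf on $\{t_i=0\}$.

The subscheme $\{t_i=0\}$ of $\ov Z$ is given by $z_{i+1}=z_i$ and the other
equations. It is thus the scheme $\ov Z$ belonging to the shorter list with
$\omega_i$ deleted. It is therefore enough to prove the claim, for every
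$n\geq1$, with $\mathcal F$ replaced by
$$
\mathcal F_I=\bigotimes_{i\in I}t_i^*\mathcal K_i .
$$

If $n=1$, then near $P$ the reduced scheme is the line $z_1=\omega_1$ with
coordinate $1/t_1$. The claim then holds because $\mathcal K_1$ is totally
wild at $\infty$.

\medskip
4. The local structure at the boundary

\medskip
Let $n\geq2$, and put $\tau_i=1/t_i$ for $i\in I$. Then \eqref{eqs} reads
$\tau_i(v_i-u_i)=u_iv_i$, so $u_i$ or $v_i$ vanishes at $P$. Let $I_2$ be the
set of $i\in I$ for which both vanish. In local coordinates at $P$, the
equations with $i\notin I_2$ have the differentials
$$
\begin{array}{ll}
du_i-d\tau_i&(i\in I,\ u_i(P)=0\neq v_i(P)),\\
dv_i+d\tau_i&(i\in I,\ v_i(P)=0\neq u_i(P)),\\
dz_{i+1}-\lambda_i\,dz_i-\mu_i\,dt_i\quad&(i\notin I).
\end{array}
$$
Here $\lambda_i\neq0$, and $\mu_i\neq0$ whenever $z_i(P)\neq\omega_i$.

We show that these forms, together with $d\tau_i$ for $i\in I$ and
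$du_i,dv_i$ for $i\in I_2$, can take arbitrary prescribed values. Once the
$d\tau_i$ are fixed, an index $i\in I$ prescribes $dz_i$ if
$z_i(P)=\omega_i$, and it prescribes $dz_{i+1}$ if $z_{i+1}(P)=\omega_i$.

Let $i<i'\leq i+n$ be cyclically consecutive members of $I$, and consider the
coordinates $z_{i+1},\dots,z_{i'}$. Only the first and the last can be
prescribed. If $i'=i+1$, the single coordinate is prescribed at most once,
because $\omega_i\neq\omega_{i+1}$. If $i'>i+1$, we solve the linking
equations backwards from $dz_{i'}$ to $dz_{i+2}$. One equation remains, with
index $i+1$. If $dz_{i+1}$ is free, we solve for it. Otherwise
$z_{i+1}(P)=\omega_i\neq\omega_{i+1}$, so $\mu_{i+1}\neq0$ and we solve for
$dt_{i+1}$.

The forms are thus linearly independent. It follows that the map
$$
\ov Z\longrightarrow\prod_{i\in I\setminus I_2}\mathbb A^1\times
\prod_{i\in I_2}C,\qquad C=\{\tau(v-u)=uv\}\subset\mathbb A^3,
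$$
given near $P$ by the $\tau_i$ and the $(\tau_i,u_i,v_i)$, is smooth at $P$.
The sheaf $\mathcal F_I$ is the pullback of an external product. By smooth
base change and the K\"unneth formula for $Rj_*$ (see [5, Th. finitude]), it
suffices to check the claim at the origin of each factor. On $\mathbb A^1$
this is total wildness again.

The cone $C$ has the equation $(\tau-u)(\tau+v)=\tau^2$. So it is the
quotient of the $(x,y)$-plane by $\pm1$, with $\tau=xy$. A sheaf is a direct
summand of the direct image of its pullback under this quotient. Hence we may
work on the plane. There the stalk in question is the cohomology of the
inertia group at $\tau=0$, with values in the tensor product of
$\mathcal K_i$ and the nearby cycles of $xy$ at the origin. Wild inertia acts
trivially on these nearby cycles, since the map $xy$ is semistable
[7, Expos\'e I, 3.3]. It has no invariants on $\mathcal K_i$. So the stalk
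vanishes.

This proves the claim, and with it Proposition 1.

\section{A large sieve inequality for Kloosterman sums}

Given $D$, $A$ and $M$, let $\Delta(r)$ be the least number such that
$$
\sum_{\substack{p\sim D\\p\nmid r}}\
\sum_{\substack{1\leq a\leq A\\(a,rp)=1}}
\Bigl|\sum_{0<|m|\leq M}\alpha_mS(\ov a,m;rp)\Bigr|^2
\leq\Delta(r)\sum_m|\alpha_m|^2
$$
for all complex numbers $\alpha_m$. For $M\leq rD^2$, the ordinary large
sieve gives $\Delta(r)\ll r^2D^3$. We save a power when $a$ and $m$ are
slightly restricted.

\medskip
{\bf Proposition 2}. Let $n\geq4$ be even and $\Lambda\geq4$. Suppose that
\begin{equation}\label{hyp}
4\Lambda\leq D\leq R\leq\Lambda^{n/2},\qquad
\Lambda^2A\leq R,\qquad\Lambda^2M\leq RD^2 .
\end{equation}
Then
$$
\sum_{r\sim R}\Delta(r)\ll_{n,\e}R^3D^3\Lambda^{-\frac1{2n}+\e}.
$$

Proposition 1 will show that certain matrices have few large eigenvalues. On
the other hand, dilation by primes turns one extremal vector into many nearly
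orthogonal ones. Such dilations were used by M. Forti and C. Viola [6] to
compare large sieve norms. Setting a multiplicity against a trace is the idea
of P. Sarnak and X. Xue [22]. For another use of traces in
${\rm SL}_2$ to bound forms with Kloosterman sums, see V. Blomer and
A. Pascadi [2].

\medskip
Proof. We may assume that $\Lambda$ is large in terms of $n$. By duality,
there are numbers $\phi_p(a)$, supported on the pairs $(p,a)$ above, with
$\sum_p\|\phi_p\|^2=1$ and
$$
\Delta(r)=\sum_{0<|m|\leq M}|U(m)|^2,\qquad
U(m)=\sum_p\sum_a\phi_p(a)S(\ov a,m;rp).
$$

\medskip
1. The dilations

\medskip
Let $\mathcal L$ be the set of primes $\ell\sim\Lambda$ which do not divide
$r$. Then $|\mathcal L|\gg\Lambda/\log\Lambda$, and $(\ell,rp)=1$. Put
$\phi_p^\ell(a)=\phi_p(a/\ell)$ if $\ell|a$, and $\phi_p^\ell(a)=0$
otherwise. Let $U^\ell$ be the sum $U$ formed with $\phi^\ell$. Since
$S(\ov{\ell a},\ell m;rp)=S(\ov a,m;rp)$, we have $U(m)=U^\ell(\ell m)$.
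Hence
\begin{equation}\label{lift}
\sum_{|m|\leq M}|U(m)|^2\leq\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}\
\sum_{|m|\leq2\Lambda M}|U^\ell(m)|^2 .
\end{equation}
The functions $\phi_p^\ell$ are supported in $1\leq a\leq2R/\Lambda<r$. We
regard them as functions on $(\mathbb Z/r\mathbb Z)^\times$.

Write the variable in the Kloosterman sum as $pz-b$, with $z$ modulo $r$ and
$1\leq b<p$. Put $\theta=b/p$. We use $\theta$ both as a real number and,
under a bar, as the residue $b\ov p$ modulo $r$. Then
$$
S(\ov a,m;rp)=\sum_be\Bigl(-\frac{\ov{rab}}p\Bigr)
\sum_{\substack{z\bmod r\\(pz-b,r)=1}}
e\Bigl(\frac{\ov{p^2a(z-\theta)}}r\Bigr)\,
e\Bigl(\frac{m(z-\theta)}r\Bigr).
$$
For a function $\psi$ on $(\mathbb Z/r\mathbb Z)^\times$, define
$$
(V_\theta\psi)(z)=r^{-1/2}\sum_a\psi(a)\,
e\Bigl(\frac{\ov{p^2a(z-\theta)}}r\Bigr)
$$
if $(pz-b,r)=1$, and $(V_\theta\psi)(z)=0$ otherwise. By Parseval's identity,
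$V_\theta$ has norm at most $1$. With
$\psi_\theta^\ell(a)=\phi_p^\ell(a)e(-\ov{rab}/p)$, we have
$$
U^\ell(m)=r^{1/2}\sum_\theta\sum_{z\bmod r}(V_\theta\psi_\theta^\ell)(z)\,
e\Bigl(\frac{m(z-\theta)}r\Bigr).
$$

Let $J=\lceil D^2/\Lambda\rceil$. Write $\theta=(j+y_\theta)/J$, where
$0\leq j<J$ is an integer and $0\leq y_\theta<1$. Let $\Theta_j$ be the set
of $\theta$ with a given $j$. The fractions $\theta$ are at least $1/(4D^2)$
apart, so $|\Theta_j|\leq5\Lambda$.

In \eqref{lift} we have $|m|\leq2rJ$. Expand $e(-my_\theta/(rJ))$ in its
power series. The numbers $Jz-j$ run over a complete system modulo $rJ$. So
Cauchy's inequality and Parseval's identity modulo $rJ$ give
\begin{equation}\label{blocks}
\sum_{|m|\leq M}|U(m)|^2\ll\frac{r^2J}{|\mathcal L|}
\sum_{\nu\geq0}\frac{(4\pi)^\nu}{\nu!}
\sum_j\sum_{\ell\in\mathcal L}\|v_{j,\nu}^\ell\|^2,
\end{equation}
where
$$
v_{j,\nu}^\ell=\sum_{\theta\in\Theta_j}y_\theta^\nu\,V_\theta\psi_\theta^\ell .
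$$

The inequality \eqref{blocks} holds for any choice of $\phi$. Put
$Y=\Lambda^{1/(2n)}$. We split $\phi$ into two parts, according as
$\|\phi_p\|^2>Y/D$ or not, and apply \eqref{blocks} to each part.

\medskip
2. The primes with $\|\phi_p\|^2>Y/D$

\medskip
There are at most $D/Y$ such primes. If $b/p$ and $b'/p'$ lie in the same
$\Theta_j$, then $|bp'-b'p|<4\Lambda$. For $p=p'$ this forces $b=b'$. For
$p\neq p'$ it leaves $O(\Lambda)$ pairs $(b,b')$. By the triangle inequality,
\begin{equation}\label{heavy}
\sum_j\|v_{j,\nu}^\ell\|^2\ll D\sum_p\|\phi_p\|^2
+\Lambda\Bigl(\sum_p\|\phi_p\|\Bigr)^2\ll\frac{\Lambda D}Y .
\end{equation}

\medskip
3. The primes with $\|\phi_p\|^2\leq Y/D$

\medskip
Let $H=\lfloor\Lambda/4\rfloor$ and
$$
F(a)=\Bigl|\frac1H\sum_{h=1}^He\Bigl(\frac{ha}r\Bigr)\Bigr|^2
=\sum_{|h|<H}c_he\Bigl(\frac{ha}r\Bigr).
$$
Then $c_h=c_{-h}\geq0$, $\sum c_h=1$ and $c_0=1/H$. Also $F(a)\geq4/\pi^2$ on
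the support of each $\psi_\theta^\ell$. Regard $F$ as a multiplication
operator and put
$$
Q_j=\sum_{\theta\in\Theta_j}V_\theta FV_\theta^* .
$$
Then $Q_j=W_jW_j^*$, where $W_j$ sends $(g_\theta)_{\theta\in\Theta_j}$ to
$\sum V_\theta F^{1/2}g_\theta$. We have $v_{j,\nu}^\ell=W_jg^\ell$, where
$$
g_\theta^\ell=y_\theta^\nu F^{-1/2}\psi_\theta^\ell,\qquad
\|g^\ell\|^2\ll\frac{\Lambda Y}D .
$$

A positive integer $a<r$ has at most $n$ prime factors in $\mathcal L$. So
each coordinate $(\theta,a)$ belongs to the supports of at most $n$ of the
vectors $g^\ell$. Hence the matrix $P=\sum_\ell g^\ell(g^\ell)^*$ has norm
$O(\Lambda Y/D)$. Its rank is at most $|\mathcal L|$. By H\"older's
inequality for traces,
\begin{equation}\label{light}
\frac1{|\mathcal L|}\sum_\ell\|v_{j,\nu}^\ell\|^2
=\frac{\Tr(W_j^*W_jP)}{|\mathcal L|}
\ll\frac{\Lambda Y}D\,|\mathcal L|^{-1/n}\,\|Q_j\|_n .
\end{equation}

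\medskip
4. The mean of $\|Q_j\|_n$

\medskip
Let $E_{\theta,h}=V_\theta\,e(h\,\cdot/r)\,V_\theta^*$. It has norm at most
$1$. Its $(z,z')$ entry is
$$
\frac1rS\bigl(h\ov p^2,\ \ov{z-\theta}-\ov{z'-\theta};\,r\bigr)
$$
when both inverses exist, and is zero otherwise. Take distinct fractions
$\theta_i=b_i/p_i$ and nonzero integers $h_i$, for $1\leq i\leq n$. Put
$$
\kappa=\prod_ih_i\prod_{i<i'}(b_ip_{i'}-b_{i'}p_i)\neq0 .
$$

By the Chinese remainder theorem,
$\Tr(E_{\theta_1,h_1}\cdots E_{\theta_n,h_n})$ is a product over the prime
powers $q$ exactly dividing $r$. Each factor is a trace of the same kind
modulo $q$, with the $h_i$ multiplied by units. So it has absolute value at
most $q$. If $q$ is a prime not dividing $\kappa$, the factor is $O_n(1)$ by
Proposition 1. Writing $r_0$ for the squarefull part of $r$, we obtain
$$
\Tr(E_{\theta_1,h_1}\cdots E_{\theta_n,h_n})\ll r^\e r_0\,(r,\kappa).
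$$

Now $Q_j=\sum T_\theta+c_0\sum E_{\theta,0}$, where
$T_\theta=\sum_{h\neq0}c_hE_{\theta,h}$. The second term has norm $O(1)$. We
apply Lemma 4 to the first. Since $r^{1/n}\ll\Lambda^{1/2}$, we get
$$
\|Q_j\|_n\ll\Lambda+r^\e\bigl(r_0\,K_j(r)\bigr)^{1/n},\qquad
K_j(r)=\sum_{\theta_i}\sum_{h_i\neq0}c_{h_1}\cdots c_{h_n}(r,\kappa).
$$
The $\theta_i$ in $K_j(r)$ are distinct. We drop the conditions $p_i\nmid r$
from this sum, so that its range no longer depends on $r$.

Since $\sum_{r\sim R}(r,\kappa)\ll R|\kappa|^\e$, we have
$\sum_{r\sim R}K_j(r)\ll R\Lambda^{n+\e}$. Also
$\sum_{r\sim R}r_0^{1/3}\ll R$, and $1/(n-1)\leq1/3$. H\"older's inequality
therefore gives
\begin{equation}\label{meanQ}
\sum_{r\sim R}\|Q_j\|_n\ll R\Lambda^{1+\e}.
\end{equation}

Finally we combine \eqref{blocks}--\eqref{meanQ}. As $J\Lambda\ll D^2$,
$$
\sum_{r\sim R}\Delta(r)\ll R^3J\Lambda D
\Bigl(\frac1Y+Y\Lambda^{-\frac1n+\e}\Bigr)
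\ll R^3D^3\Lambda^{-\frac1{2n}+\e}.
$$
This proves Proposition 2.

\section{A mean value estimate for zeta sums}

{\bf Proposition 3}. Let $w$ be a smooth real function supported in
$[\frac12,2]$, and let $k\geq3$ be an integer. If
$N^{3/2}\leq T\leq N^{3-3/k}$, then
$$
\int_T^{2T}\Bigl|\sum_nw\Bigl(\frac nN\Bigr)n^{it}\Bigr|^6dt
\ll_{w,k}N^{6-\frac1{2000k^2}}.
$$

We cover a short arc by overlapping intervals, as in Jutila's circle method
[14], and we take factorable denominators, as R. Munshi [19] does. Lemma 3
will show that very little of the arc is poorly covered.

\medskip
Proof. Let $X=N^3$ be large, and let $G(\alpha)$ be as in Section 2. Put
$$
K=X^{1/2},\quad D=K^{1/k},\quad L=D^{3/8},\quad\Lambda=D^{1/9},\quad
B=X^{1/(10^4k^2)}.
$$
Then $K\leq T\leq X/D^2$. Let
$$
I=\Bigl[\frac T{100X},\frac{4T}X\Bigr].
$$

Choose a smooth function $V$, supported in $[\frac1{10},10]$ and equal to $1$
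on $[\frac18,8]$. By Fourier inversion,
$$
\Bigl(\sum_nw\Bigl(\frac nN\Bigr)n^{it}\Bigr)^3=\int_{\mathbb R}G(\alpha)
\int V\Bigl(\frac xX\Bigr)x^{it}e(-\alpha x)\,dx\,d\alpha .
$$
For $T\leq t\leq2T$ and $\alpha\notin I$, the inner integral is
$O(X(T+X|\alpha|)^{-10})$. So these $\alpha$ contribute $O(1/X)$. The
remaining part is
$$
\int V\Bigl(\frac xX\Bigr)g(x)x^{it}dx,\qquad
g(x)=\int_IG(\alpha)e(-\alpha x)\,d\alpha .
$$
Apply Plancherel's theorem to the Mellin transform and then to the Fourier
transform. We find that the integral in Proposition 3 is
$\ll1+X\int_I|G(\alpha)|^2d\alpha$. Since $B^2=N^{3/(5000k^2)}$, it suffices
to prove
\begin{equation}\label{goal}
\int_I|G(\alpha)|^2d\alpha\ll X^{1+\e}B^{-2}.
\end{equation}

\medskip
1. The contribution of the major arcs

\medskip
Let $\mathfrak M$ be the set of $\alpha\in I$ for which
$$
|d\alpha-b|\leq\frac1{KB}
$$
with some coprime $b,d$ and $1\leq d\leq K/B$. Write $\alpha=b/d+\beta$, and
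use Lemma 6 with $M=Y^3X^{\e-1}$. Here $Y\leq2K/B$, so
$M\ll X^\e KB^{-3}$. By \eqref{onemod}, the terms $G_f$ contribute
$$
\ll X^{1+\e}\sum_{d\leq K/B}\frac1{dKB}\Bigl(d+\frac K{B^3}\Bigr)
\ll X^{1+\e}B^{-2}.
$$

For the error term in \eqref{vor}, note that either $b=0$ and $\beta\in I$,
or $1\leq b\ll dT/X$. So it contributes
$$
\ll\frac{X^{1+\e}}T+\sum_{d\leq K}\frac{dT}X\cdot\frac{X^{1+\e}}{d^2}
\ll X^\e T\ll X^{1+\e}B^{-2}.
$$

\medskip
2. The contribution of the poorly covered points

\medskip
Let $\alpha\in I\setminus\mathfrak M$. Dirichlet's theorem gives coprime
$b,d$ with $d\leq KB$ and $|d\alpha-b|\leq1/(KB)$. Necessarily $d>K/B$. So by
Lemma 5,
\begin{equation}\label{sup}
G(\alpha)\ll X^{2/3+\e}.
\end{equation}

The lattice $\{(d/K,K(d\alpha-b)):d,b\in\mathbb Z\}$ has determinant $1$. Its
first minimum in the maximum norm exceeds $1/B$. By Minkowski's second
theorem, it has a basis of vectors of norm at most $B$. Thus there are
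integers $b,b',d,d'$ with
\begin{equation}\label{basis}
1\leq d,d'\leq KB,\qquad|d\alpha-b|,\ |d'\alpha-b'|\leq\frac BK,\qquad
bd'-b'd=\pm1 .
\end{equation}
These conditions imply $d+d'\geq K/B$. Given $(d,d')$, they determine $b$
modulo $d$ and $b'$ modulo $d'$ up to sign. So each pair $(d,d')$ serves a
set of $\alpha\in I$ of measure $O(B^2/X)$.

Let $\mathcal X$ be the set of coprime pairs $(x,y)$ with $x,y\sim L$. For
$p\sim D$ put
$$
\Omega_p=\{-y\ov x\bmod p:\ (x,y)\in\mathcal X\}.
$$
Since $4L^2<D$, we have $|\Omega_p|=|\mathcal X|\asymp L^2$. Write
$$
E=\sum_{p\sim D}\frac{|\mathcal X|}{p-1}\asymp\frac{L^2}{\log D}.
$$
Call a coprime pair $d,d'\leq KB$ \emph{bad} if there are at most $E/2$
primes $p\sim D$ with $p\nmid dd'$ and $d\ov{d'}\in\Omega_p$.

To count the bad pairs, put
$$
\xi_p={\bf 1}_{\Omega_p}(d\ov{d'})-\frac{|\mathcal X|}{p-1}
$$
if $p\nmid dd'$, and $\xi_p=0$ otherwise. Then
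$\xi_p=\sum c_\chi\chi(d)\ov\chi(d')$, where $\chi$ runs over the
nonprincipal characters modulo $p$ and
$\sum|c_\chi|^2\leq|\mathcal X|/(p-1)$.

Let $\Xi(d,d')$ be the $k$-th elementary symmetric function of the $\xi_p$.
It is a linear combination of the values $\chi(d)\ov\chi(d')$, with $\chi$
primitive of modulus at most $2^kK$. The sum of the squared moduli of its
coefficients is at most $E^k$. By the dual form of Lemma 3,
$$
\sum_{\substack{d,d'\leq KB\\(d,d')=1}}|\Xi(d,d')|^2\ll X^{1+\e}B^2E^k .
$$

For a bad pair we have $\sum\xi_p\leq-E/2+O_k(1)$. All the power sums of the
$\xi_p$ are $O(E)$, because $|\xi_p|\leq1$ and $\sum|\xi_p|\leq2E$. Newton's
identities give
$$
\Xi=\frac1{k!}\Bigl(\sum_p\xi_p\Bigr)^k+O_k(E^{k-1}),
$$
so that $|\Xi|\gg E^k$. Since $L^{2k}=X^{3/8}$, there are
$O(X^{5/8+\e}B^2)$ bad pairs. By \eqref{sup}, the points
$\alpha\in I\setminus\mathfrak M$ which satisfy \eqref{basis} with a bad pair
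contribute
$$
\ll X^{5/8+\e}B^2\cdot\frac{B^2}X\cdot X^{4/3}
=X^{23/24+\e}B^4\ll XB^{-2}.
$$

\medskip
3. The contribution of the remaining points

\medskip
Let $\alpha$ satisfy \eqref{basis} with a pair which is not bad. For
$(x,y)\in\mathcal X$ put
$$
a=xb+yb',\qquad c=xd+yd'.
$$
The fractions $a/c$ are reduced and distinct. They satisfy
$$
\frac{KL}B\leq c\leq4KLB,\qquad
\Bigl|\alpha-\frac ac\Bigr|\leq\frac{4B^2}X,\qquad
1\leq a\leq A:=\frac{20KLB}{D^2}.
$$

Let $\mathcal C$ be the set of integers in $[KL/B,4KLB]$ which have a prime
factor $p\sim D$. More than $E/2$ primes $p\sim D$ divide one of our
denominators, and each denominator has at most $2k$ such factors. So $\gg E$
of the fractions have $c\in\mathcal C$. Hence the remaining points contribute
\begin{equation}\label{cover}
\ll\frac{X^\e B^2}{XL^2}\ \max_{|\beta|\leq4B^2/X}\Sigma(\beta),\qquad
\Sigma(\beta)=\sum_{c\in\mathcal C}\
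\sum_{\substack{1\leq a\leq A\\(a,c)=1}}
\Bigl|G\Bigl(\frac ac+\beta\Bigr)\Bigr|^2 .
\end{equation}

We apply Lemma 6 with $M=KL^3B^{10}$, which is admissible since
$Y\leq20KLB^3$. The error term contributes $O(X^{2+\e}B^2D^{-2})$ to
$\Sigma(\beta)$. By Cauchy's inequality, the rest of $\Sigma(\beta)$ is
$$
\ll X^\e\sum_{c\in\mathcal C}\sum_{f|c}\sum_a|G_f(a,c,\beta)|^2.
$$

Since $A<c$, \eqref{onemod} gives
$$
\sum_a|G_f(a,c,\beta)|^2\ll X^{1+\e}KLB^{23}
\Bigl(\frac1f+\frac{L^2}{f^2}\Bigr).
$$
There are $O(KLB/f)$ multiples of $f$ in $\mathcal C$. There are $O(KLB/D)$
members of $\mathcal C$ divisible by $p^2$ for some $p\sim D$. So the terms
with $f>L^2$, together with the terms having such a square factor,
contribute
\begin{equation}\label{easy}
\ll X^{2+\e}L^2B^{24}\Bigl(\frac1{L^2}+\frac{L^2}D\Bigr)
\ll X^{2+\e}L^2B^{24}D^{-1/4}.
\end{equation}

In the other terms, $f\leq L^2<D$ and $c=frp$, with $p\sim D$ and
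$p\nmid r$. We divide the values of $r$ into $O(\log X)$ ranges $r\sim R$,
where
$$
\frac{KL}{4BDf}\leq R\leq K .
$$
We use Proposition 2 with $n=18k$, and with $M/f^2$ in place of $M$. The
conditions \eqref{hyp} hold, because $K=\Lambda^{n/2}$,
$R\geq D^{13/8}/(4B)$, and
$$
\frac{\Lambda^2A}R\leq80B^2D^{-1/36},\qquad
\frac{\Lambda^2M}{f^2RD^2}\leq4B^{11}D^{-1/36}.
$$

To make the coefficients independent of $p$, write
$$
A_f(m;frp,\beta)=A_f(m;frD,\beta)
+\int_D^p\frac{\partial}{\partial y}\bigl(A_f(m;fry,\beta)\bigr)dy .
$$
By Cauchy's inequality in $y$ and \eqref{coef}, the terms with given $f$ and
$R$ contribute
\begin{align}
&\ll\frac{X^{2+\e}f^2}{(fRD)^4}\cdot\frac M{f^2}\sum_{r\sim R}\Delta(r)
\notag\\
&\ll\frac{X^{2+\e}M}{f^3\cdot fRD}\Lambda^{-\frac1{2n}}
\ll\frac{X^{2+\e}L^2B^{11}}{f^3}\Lambda^{-\frac1{2n}}.\label{hard}
\end{align}

We sum \eqref{hard} over $f$ and $R$, and insert it and \eqref{easy} in
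\eqref{cover}. The remaining points thus contribute
$$
\ll X^{1+\e}\bigl(B^{26}D^{-1/4}+B^{13}\Lambda^{-\frac1{2n}}\bigr).
$$
Now $D^{1/4}\geq B^{28}$ and $\Lambda^{1/(2n)}=X^{1/(648k^2)}\geq B^{15}$.
This gives \eqref{goal}, and Proposition 3 follows.

\section{The proof of the Theorem}

Put
$$
\eta=2\sigma-1,\qquad k=\Bigl\lfloor\frac6\eta\Bigr\rfloor+1,\qquad
\delta=\frac1{2000k^2},\qquad N_0=T^{\frac1{3-\eta-\delta}}.
$$
Then $0<\eta\leq\frac12$ and $k\leq7/\eta$. Fix a small $\e>0$ and let $T$ be
large. We shall show that the number of zeros $\rho=\beta+i\gamma$ with
$\beta\geq\sigma$ and $\gamma\sim T$ is
\begin{equation}\label{target}
\ll T^{1+O(\e)}N_0^{-2\eta}=T^{O(\e)}N_0^{3-3\eta-\delta}.
\end{equation}

We detect the zeros in the usual way. Let $w_0$ be smooth, with
$0\leq w_0\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$w(x)=w_0(x)-w_0(2x)$. Let $U_0$ and $U_1$ be the powers of $2$ in
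$[T^{1/20},2T^{1/20})$ and $[T^2,2T^2)$. By Mellin inversion,
$\sum w_0(n/U_1)n^{-\rho}=\zeta(\rho)+O(1/T)$. Therefore
$$
\sum_nw_0\Bigl(\frac n{U_0}\Bigr)n^{-\rho}
+\sum_{U_0<N=2^i\leq U_1}\ \sum_nw\Bigl(\frac nN\Bigr)n^{-\rho}\ll\frac1T .
$$

Suppose that every sum involving $w$ is at most $T^{-2\e}$ in absolute value.
Multiplying by $\sum_{m\leq T^\e}\mu(m)m^{-\rho}$, we get
$$
1+\sum_{T^\e<n\leq4T^{1/10}}c_nn^{-\rho}=o(1),\qquad|c_n|\leq d(n).
$$
Then some dyadic part of the last sum is $\gg1/\log T$.

In either case, $\rho$ satisfies one of $O(\log T)$ inequalities
\begin{equation}\label{detect}
\Bigl|\sum_{N/2\leq n\leq2N}c_nn^{-\rho}\Bigr|\geq N^{-40\e},
\qquad T^\e\leq N\leq2T^2 .
\end{equation}
The coefficients do not depend on $\rho$, and $|c_n|\leq d(n)$. If
$N>4T^{1/10}$, then $c_n=w(n/N)$.

Fix one of these inequalities, and let $\mathcal N$ be the number of our
zeros which satisfy it. Put $P(t)=\sum c_nn^{-it}$. For $\frac12\leq x\leq2$
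we can write $x^{-\beta}=\int\kappa_\beta(u)x^{-iu}du$, where $\kappa_\beta$
decays rapidly, uniformly for $0\leq\beta\leq1$. So \eqref{detect} implies
$$
\int_{|u|\leq N^\e}|P(\gamma+u)|\,du\gg N^{\sigma-40\e}.
$$
A unit interval contains $O(\log T)$ of the ordinates. By H\"older's
inequality, for any positive integer $j$ with $N^j\leq T^5$,
\begin{equation}\label{count}
\mathcal N\ll T^{O(\e)}N^{-j(1+\eta)}\int_{T/2}^{4T}|P(t)|^{2j}dt .
\end{equation}

Let $N_1=T^{1/(3-\eta/2)}$, so that $T^{1/3}<N_1\leq N_0^{1-\eta/6}$. There
are three cases.

\medskip
1. $N\geq N_0$.

\medskip
Let $\widetilde w$ be the Mellin transform of $w$. For $T/2\leq t\leq4T$,
$$
P(t)=\frac1{2\pi}\int\widetilde w(\tfrac12+iu)N^{\frac12+iu}
\zeta(\tfrac12+it+iu)\,du+O(1),
$$
since the residue $\widetilde w(1-it)N^{1-it}$ is negligible. By Lemma 2,
$\int|P|^4dt\ll T^{1+\e}N^2$. With $j=2$, \eqref{count} gives
$$
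\mathcal N\ll T^{1+O(\e)}N^{-2\eta}\leq T^{1+O(\e)}N_0^{-2\eta}.
$$

\medskip
2. $N_1\leq N<N_0$.

\medskip
Since $3/k<\eta/2$, Proposition 3 applies at each of the heights $T/2$, $T$
and $2T$. With $j=3$, \eqref{count} gives
$$
\mathcal N\ll T^{O(\e)}N^{3-3\eta-\delta}\leq T^{O(\e)}N_0^{3-3\eta-\delta}.
$$

\medskip
3. $N<N_1$.

\medskip
Let $j$ be the least integer with $N^j\geq N_0^2$. Then
$3\leq j\ll1/\e$. If $j=3$, we have $N^j\leq N_1^3$. If $j\geq4$, we have
$N^j\leq N_0^{2j/(j-1)}\leq N_0^{8/3}$. In both cases
$N^j\leq N_0^{3-\eta/2}$. Applying Lemma 1 to $P^j$ in \eqref{count}, we get
\begin{align*}
\mathcal N&\ll T^{O(\e)}\bigl(TN^{-j\eta}+N^{j(1-\eta)}\bigr)\\
&\ll T^{O(\e)}\bigl(TN_0^{-2\eta}+N_0^{3-3\eta-\eta/4}\bigr).
\end{align*}
This suffices, because $\delta\leq\eta/4$.

\medskip
We have now proved \eqref{target}. Apart from $O(\e)$, its exponent of $T$ is
$$
1-\frac{2\eta}{3-\eta-\delta}\leq1-\frac{2\eta}{3-\eta}-\frac{2\eta\delta}9
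=\frac{3(1-\sigma)}{2-\sigma}-\frac{2\eta\delta}9 .
$$
Since $k\leq7/\eta$,
$$
\frac{2\eta\delta}9\geq\frac{\eta^3}{441000}
=\frac{(\sigma-\frac12)^3}{55125}.
$$
We take $\e$ small in terms of $\sigma$ and sum over dyadic ranges of
$\gamma$. This yields \eqref{main}, and the Theorem is proved.

\section{Some remarks}

The exponents in \eqref{ingham} and \eqref{gm} meet at $\sigma=\frac7{10}$,
where both equal $\frac{30}{13}(1-\sigma)$. Use the Theorem up to a point
slightly beyond $\frac7{10}$, and \eqref{gm} from there on. It follows that
$$
N(\sigma,T)\ll T^{A_0(1-\sigma)+\e}\qquad(\tfrac12\leq\sigma\leq1)
$$
for some constant $A_0<\frac{30}{13}$.

We have made no attempt to optimize the constant $10^{-5}$. The saving is
cubic in $\sigma-\frac12$ for the following reason. One factor comes from the
length $\Lambda$ of the dilations, a second from the order $n$ of the trace,
and a third from balancing the fourth and sixth moments. In particular, the
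slope $-\frac43$ of Ingham's exponent at $\sigma=\frac12$ is not changed by
our argument.

\end{document}
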